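\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\e}{\varepsilon}
\newcommand{\be}{\overline{\varepsilon}}
\newcommand{\E}{\mathsf E}
\newcommand{\HH}{\mathcal H}
\newcommand{\LL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cC}{\mathcal C}
\newcommand{\cT}{\mathcal T}
\newcommand{\kk}{\mathbf k}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\wid}{wd}
\DeclareMathOperator{\dist}{dist}

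\begin{document}

\title[Almost global existence for periodic water waves]{Almost global existence for multi-dimensional periodic water waves with Gevrey data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider gravity-capillary water waves in infinite depth, with a periodic interface of dimension $d\ge2$. For almost all values of gravity and surface tension, we prove that Gevrey (in particular analytic) data of size $\e$ lead to solutions that stay regular and of size $\e$ up to time $\e^{-M}$, for every $M$. For data that have only Sobolev regularity we reach the time $\e^{-2}\log(1/\e)$. The longest lifespan previously known was $\e^{-2}$, for $d=2$.

The main step is to construct operators that almost commute with the quasilinear flow, at all frequencies up to an arbitrary power of $1/\e$. Conjugating by their exponentials, we show that the energy which reaches still higher frequencies is exponentially small.
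\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{The water waves system}
Consider an incompressible, inviscid and irrotational fluid that fills the region $\{(x,y)\in\T^d\times\R: y<h(x,t)\}$, where $\T^d=(\R/2\pi\Z)^d$. The physical case is $d=2$. Let $\phi$ be the trace of the velocity potential on the interface, and $G(h)$ the Dirichlet--Neumann operator. With gravity $g>0$ and surface tension $\sigma>0$, the motion is governed by
\begin{equation}\label{WW}
\left\{\begin{aligned}
\partial_th&=G(h)\phi,\\
\partial_t\phi&=-gh+\sigma\,\mathrm{div}\Big[\frac{\nabla h}{(1+|\nabla h|^2)^{1/2}}\Big]-\frac12|\nabla\phi|^2+\frac{(G(h)\phi+\nabla h\cdot\nabla\phi)^2}{2(1+|\nabla h|^2)},
\end{aligned}\right.
\end{equation}
see \cite{La}. The mean of $h$ is conserved and we take it to be zero. The mean of $\phi$ does not affect the motion. By Zakharov \cite{Za}, the system reads $\partial_th=\nabla_\phi\HH$, $\partial_t\phi=-\nabla_h\HH$, with
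\begin{equation}\label{Ham}
\HH=\int_{\T^d}\frac12\phi\,G(h)\phi+\frac g2h^2+\sigma\big(\sqrt{1+|\nabla h|^2}-1\big)\,dx .
\end{equation}
Its linearization at rest is $\partial_tU+i\Lambda U=0$, where
\[
U:=\sqrt{g+\sigma|\nabla|^2}\,h+i|\nabla|^{1/2}\phi,\qquad \Lambda:=\sqrt{g|\nabla|+\sigma|\nabla|^3}.
\]

\subsection{Local regularity}\label{local}
We use the local theory in the following standard form. If $N_0$ is large in terms of $d$, then any data in $H^{N_0+1}\times H^{N_0+1/2}(\T^d)$ generate a unique maximal solution, continuous with values in this space. If the maximal time is finite, then the norm of the solution is unbounded. See Alazard--Burq--Zuily \cite{ABZ}, where this is written for $\R^d$. The periodic version has the same proof, and is the one used in \cite{IP,FMM}. For data of size $\e$ the local theory gives a lifespan of order $\e^{-1}$.

\subsection{Long-time regularity on tori}
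On $\R^2$, dispersion leads to global solutions for small localized data \cite{DIPP}. On a torus there is no decay, and one relies on normal forms. For $d=1$ and generic parameters, solutions are \emph{almost global}: they exist up to time $\e^{-M}$ for every $M$. This was proved by Berti--Delort \cite{BD} for even data, and by Berti--Maspero--Murgante \cite{BMM} in general. These proofs reduce the quasilinear part of the equation to constant coefficients, which is not possible when $d\geq2$.

For $d=2$, Ionescu--Pusateri \cite{IP} were the first to go beyond the local theory. They obtained the lifespan $\e^{-5/3}[\log(2/\e)]^{-2}$ for almost all $g/\sigma$. Feola--Montalto--Murgante \cite{FMM} recently improved this to $c\,\e^{-2}$, by a quasi-resonant normal form. To our knowledge this is the best result so far.

In higher dimensions, almost global existence is known for many \emph{semilinear} equations whose small divisors degenerate with the largest frequency. See Bernier--Faou--Gr\'ebert \cite{BFG}, Bambusi--Feola--Montalto \cite{BFM} and Bambusi--Bernier--Gr\'ebert--Imekraz \cite{BBGI}. These results do not apply to \eqref{WW}, whose nonlinearity has the same order as $\Lambda$.

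\subsection{The main theorem}
Let $\Pi_{>X}$ denote the projection on the frequencies $|\xi|>X$, and let $\Pi_{\le X}=1-\Pi_{>X}$. Our theorem bounds the lifespan from below in terms of the high-frequency tail of the data.

\begin{theorem}\label{main}
Let $d\ge2$ and $g/\sigma\notin\mathcal N$, where $\mathcal N\subset(0,\infty)$ is the null set of Lemma \ref{divisors}. Let $M\ge10$ be an integer, and let $N_0$ be a multiple of $3$ that is large enough in terms of $M$ and $d$. Then there are $\e_0,c,C>0$ with the following property. Assume that $\int h_0\,dx=0$ and
\[
\|U_0\|_{H^{N_0}}\le\e\le\e_0,\qquad\text{and set}\qquad \tau:=\|\Pi_{>\e^{-M}}U_0\|_{L^2}.
\]
Then \eqref{WW} has a unique solution $(h,\phi)\in C([0,T_\e];H^{N_0+1}\times H^{N_0+1/2})$ with data $(h_0,\phi_0)$, where
\begin{equation}\label{time}
T_\e=c\,\e^{-2}\min\big\{\e^{-M},\ \log(1/\tau)\big\}.
\end{equation}
Moreover, $\|U(t)\|_{H^{N_0-1/4}}\le C\e$ for all $t\in[0,T_\e]$.
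\end{theorem}

\begin{corollary}\label{cor}
Let $d\ge 2$, $g/\sigma\notin\mathcal N$ and $\int h_0\,dx=0$.

(i) (Gevrey data.) Let $a>0$, $\beta\in(0,1]$ and $M,m\geq1$. If $\|e^{a|\nabla|^\beta}U_0\|_{L^2}\le\e$ and $\e$ is small enough, then the solution exists on $[0,\e^{-M}]$, and $\|U(t)\|_{H^m}\lesssim\e$ on this interval.

(ii) (Sobolev data.) Let $N_0$ be a large multiple of $3$. If $\|U_0\|_{H^{N_0}}\le\e$ and $\e$ is small enough, then the solution exists up to time $c\,\e^{-2}\log(1/\e)$, and $\|U(t)\|_{H^{N_0-1/4}}\lesssim\e$ up to that time.
\end{corollary}

\begin{proof}
For (ii), use $\tau\le\e$. For (i), apply the theorem with an integer $M'\ge\max(10,M/\beta)$ in place of $M$, with $N_0\geq m+1$, and with $\e'=C'\e\ge\|U_0\|_{H^{N_0}}$ in place of $\e$. Then $\log(1/\tau)\ge a(\e')^{-M'\beta}$, so the lifespan is $\gtrsim\e^{-M-2}$.
\end{proof}

\begin{remark}
We do not prove almost global existence for all Sobolev data, and we do not know whether it holds. The theorem shows that the only possible obstruction is the part of the data beyond an arbitrary fixed power of $1/\e$: after a Fourier truncation at $\e^{-M}$, all data in the Sobolev ball have lifespan at least $c\,\e^{-M-2}$.

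The logarithm in (ii) is the softer part of the result. Unlike \cite{IP,FMM}, we lose a quarter of a derivative in the uniform bound, and for the top norm we only prove $\|U(t)\|_{H^{N_0}}\lesssim\e^{1/2}e^{C\e^2t}$. Our regularity threshold is also much larger than the value $N_0=30$ of \cite{IP}.
\end{remark}

\subsection{Main ideas of the proof}
We propagate a weighted Fourier norm. The weight is at least polynomial, grows like a Gevrey weight in a range of frequencies beyond $\e^{-M}$, and is capped there at $e^L$, where $L\approx\e^2T_\e$. We treat three ranges of frequencies separately.

\subsubsection{Low frequencies} For $|\xi|\le\e^{-\delta}$ with $\delta$ small, the small divisors cost only a small power of $\e$. A finite-dimensional Birkhoff normal form applies, as in \cite{BFG,BFM,BBGI}. This is the only place where $g/\sigma$ has to be generic.

\subsubsection{Intermediate frequencies} Let $\e^{-\delta}\le\lambda\le\e^{-C}$, with $C$ arbitrarily large. On the shell $|\xi|\approx\lambda$ the solution obeys a linear system, which is a perturbation of $\Lambda$ of order $3/2$. We construct an operator $I(t)$ that is close to a cutoff to the shell and commutes with this system up to an arbitrary power of $\e$.

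The construction is a quantum version of the argument of Nekhoroshev \cite{Ne}. For linear Schr\"odinger equations with lower order perturbations, such arguments are due to Bambusi--Langella--Montalto \cite{BLM} and Bambusi--Langella \cite{BL}, following Bourgain \cite{Bo}. A resonant normal form on Bourgain-type blocks is also central in \cite{FMM}. Our perturbation has full order, so each step gains a power of $\e$ instead of derivatives. This is why $\lambda$ has to be polynomial in $1/\e$.

A polynomially small flux through the shell would improve the lifespan only by a logarithm. We therefore conjugate the equation by $e^{nI(t)}$, with $n$ as large as a small power of $\lambda$, in the spirit of Combes--Thomas \cite{CT}. The flux then becomes exponentially small. For this step it is essential that $I$ is a scalar operator up to an error $\lambda^{-1/4}$. This holds because the coupling between $h$ and $\phi$ in the Hessian of $\HH$ has lower order.

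\subsubsection{Very high frequencies} Here we use the quadratic form of the paralinearized Hamiltonian as an energy. It grows at most like $e^{C\e^2t}$, the same rate as in \cite{FMM}. The input into this range is smaller than $e^{-L}$, so the growth is harmless as long as $\e^2t\ll L$.

\subsection{Organization}
Section \ref{S2} contains the small divisor bounds, the expansion of the Hamiltonian and the bootstrap proposition. In Section \ref{S3} we paralinearize the system. Section \ref{S4} proves the linear estimate on a shell, and can be read on its own. Low and intermediate frequencies are treated in Section \ref{S5}, and very high frequencies in Section \ref{S6}.

\section{Preliminary lemmas and the bootstrap proposition}\label{S2}

Replacing $(h,\phi)(t)$ by $(h,\sigma^{-1/2}\phi)(\sigma^{-1/2}t)$, we may assume that $\sigma=1$. We normalize the measure on $\T^d$, write $D=-i\nabla$, and denote by $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ the inner product and the norm of $L^2$. Let $\Z^d_*=\Z^d\setminus\{0\}$. For functions of mean zero we set
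\[
\|f\|_{H^m}^2=\sum_{\xi\in\Z^d_*}|\xi|^{2m}|\wh f(\xi)|^2,\qquad \|f\|_{A^m}=\sum_{\xi\in\Z^d_*}|\xi|^m|\wh f(\xi)|.
\]

\subsection{Small divisors}
The following lemma and its proof are of a standard type, see for instance \cite{BG,BD}.

\begin{lemma}\label{divisors}
There is a null set $\mathcal N\subset(0,\infty)$ such that, for $g\notin\mathcal N$ and $r\geq1$,
\[
\Big|\sum_{i=1}^ml_i\,n_i^{1/4}(g+n_i)^{1/2}\Big|\gtrsim_{g,r}X^{-r(3r+5)}
\]
whenever $1\le m\le r$, $1\le n_1<\dots<n_m\le X$ are integers, and $l_i$ are integers with $1\le|l_i|\le r$.
\end{lemma}

\begin{proof}
Restrict $g$ to a bounded interval and call the sum $f(g)$. Then $f^{(j)}=c_j\sum_iu_ix_i^j$, where $c_j\ne0$, $|u_i|\ge1$ and $x_i=(g+n_i)^{-1}$. The points $x_i\in(0,1]$ are separated by $\gtrsim X^{-2}$. Inverting the Vandermonde matrix gives $\max_{j<m}|f^{(j)}(g)|\gtrsim X^{-2r}$. Also $|f^{(j)}|\lesssim X$ for $j\le r$.

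We can thus cut the interval into $O(X^{2r+1})$ pieces, on each of which one derivative of order less than $r$ is $\gtrsim X^{-2r}$ in absolute value. By the usual sublevel set estimate, $\{|f|\le X^{-r(3r+5)}\}$ has measure $\lesssim X^{2r+1}X^{-3r-3}$ for large $X$. There are $O(X^r)$ functions $f$, and $\sum_XX^{-2}<\infty$. The Borel--Cantelli lemma gives the claim for all large integers $X$, and hence for all $X$.
\end{proof}

\subsection{Expansion of the Hamiltonian}
We use the real, mean zero, canonical variables
\[
z=(z^1,z^2),\qquad z^1=(\Lambda/|\nabla|)^{1/2}h,\qquad z^2=(|\nabla|/\Lambda)^{1/2}\phi .
\]
Then $U=\Lambda^{1/2}(z^1+iz^2)$, so $\|U\|_{H^m}\approx\|z\|_{H^{m+3/4}}$. The system \eqref{WW} becomes
\begin{equation}\label{eqz}
i\partial_tz=\E\,\nabla\HH(z),\qquad \E:=\begin{pmatrix}0&i\\-i&0\end{pmatrix},\qquad\E^*=\E,\quad\E^2=1 .
\end{equation}
For $\kk=(k_1,\dots,k_j)\in(\Z^d_*)^j$, $j\ge1$, we write $k=\sum k_i$ and $|\kk|=\sum|k_i|$, and we define
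\[
\Omega_\kk:=\{\xi\in\C^d:\ |\Re\xi|>4|\kk|,\ |\Im\xi|<|\Re\xi|/10\}.
\]

\begin{lemma}\label{expansion}
If $\|z\|_{A^2}$ is small, then
\[
\HH(z)=\frac12\langle\Lambda z,z\rangle+\sum_{j\ge3}\ \sum_{\xi_1+\dots+\xi_j=0}m_j(\xi_1,\dots,\xi_j)[\wh z(\xi_1),\dots,\wh z(\xi_j)].
\]
Here $m_j(\xi_1,\dots,\xi_j)$ is a $j$-linear form on $\C^2$. It is invariant under simultaneous permutations of frequencies and arguments, and its coefficients are conjugated when all frequencies change sign. Moreover:

(i) $|m_j(\xi_1,\dots,\xi_j)|\le C^j\prod_i|\xi_i|^{3/4}$.

(ii) The function $\xi\mapsto m_{j+2}(k_1,\dots,k_j,\xi,-\xi-k)$ has a holomorphic extension to $\Omega_\kk$, bounded by $C^j|\xi|^{3/2}\prod_i|k_i|^2$. The coefficients in which the last two arguments are one $z^1$ and one $z^2$ are bounded by $C^j|\xi|\prod_i|k_i|^2$.

(iii) If $j=1$ and $\xi\in\Omega_\kk\cap\Z^d$, then all coefficients are bounded by $C|\xi||k_1|^2$.
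\end{lemma}

\begin{proof}
{\bf Step 1.} Flatten the interface by $y\mapsto y+h(x)$. Then $\langle G(h)\phi,\phi\rangle$ is the minimum of $\langle(1+B)\nabla_{x,y}\Phi,\nabla_{x,y}\Phi\rangle$ over the functions $\Phi$ on $\T^d\times\R_-$ with trace $\phi$, where
\[
B=\begin{pmatrix}0&-\nabla h\\-\nabla h^{T}&|\nabla h|^2\end{pmatrix}.
\]
Let $v=\nabla_{x,y}e^{y|\nabla|}\phi$. Let $\mathbb P$ be the orthogonal projection onto the gradients of functions that vanish at $y=0$, so that $\mathbb Pv=0$. The gradient of the minimizer is $\sum_{n\ge0}(-\mathbb PB)^nv$, and therefore
\begin{equation}\label{chain}
\langle G(h)\phi,\phi\rangle=\langle|\nabla|\phi,\phi\rangle+\sum_{n\ge0}\langle B(-\mathbb PB)^nv,v\rangle .
\end{equation}

The projection is a Fourier multiplier in $x$. Let $e$ be the vertical unit vector. Then $\mathbb P(0)=e\otimes e$. For $\xi\neq0$ we have $\mathbb P(\xi)F=(i\xi f,f')$, where $f''-|\xi|^2f=i\xi\cdot F_x+F_y'$ and $f(0)=0$. The Green function of this problem is
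\[
\big(e^{|\xi|(y+y')}-e^{-|\xi||y-y'|}\big)/(2|\xi|).
\]
So $\mathbb P(\xi)$ is $e\otimes e$ plus an integral operator with kernel $O(|\xi|e^{-|\xi||y-y'|/2})$. Replacing $|\xi|$ by $(\xi\cdot\xi)^{1/2}$ in the formula extends $\mathbb P(\xi)$ holomorphically to the cone $|\Im\xi|<|\Re\xi|/5$, with the same bound. In particular $\mathbb P(\xi)$ is uniformly bounded on $L^1(\R_-)$ and on $L^\infty(\R_-)$. The function $v_\xi=(i\xi,|\xi|)e^{|\xi|y}$ extends in the same way, with $\|v_\xi\|_{L^1}\lesssim1$ and $\|v_\xi\|_{L^\infty}\lesssim|\xi|$.

{\bf Step 2.} The coefficient of $\wh\phi(\xi')\wh h(\eta_1)\cdots\wh h(\eta_m)\wh\phi(\xi'')$ in \eqref{chain} is a sum of at most $2^m$ integrals
\[
\pm\int_{-\infty}^0v_{\xi''}\cdot B_n\mathbb P(\zeta_n)B_{n-1}\cdots\mathbb P(\zeta_1)B_0v_{\xi'}\,dy .
\]
Each $B_l$ is a constant matrix, linear or bilinear in the $\eta_i$, and each $\zeta_l$ is a partial sum $\xi'+\eta_1+\dots+\eta_i$. We place one of $v_{\xi'},v_{\xi''}$ in $L^1$ and the other in $L^\infty$. This bounds the coefficient by
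\begin{equation}\label{minbound}
C^m\min(|\xi'|,|\xi''|)\prod_i|\eta_i| .
\end{equation}
The surface energy contributes only terms of even degree in $h$, with polynomial coefficients bounded by $C^m\prod|\eta_i|$. Passing from $(h,\phi)$ to $z$ multiplies each $h$ by a factor $\approx|\xi|^{-1/4}$ and each $\phi$ by a factor $\approx|\xi|^{1/4}$, and these factors are holomorphic in the cone. Since the minimum is at most the geometric mean, symmetrization gives (i).

Suppose now that the frequencies are $k_1,\dots,k_j,\xi,-\xi-k$, in some order. Each $\zeta_l$ is either independent of $\xi$, or equal to $\pm\xi+k'$ with $|k'|\le|\kk|$. In the second case it lies in the cone when $\xi\in\Omega_\kk$. This gives the extension in (ii), and \eqref{minbound} still holds for it. If exactly one of the two large frequencies is carried by $\phi$, then the minimum in \eqref{minbound} is at most some $|k_i|$. The total power of $|\xi|$ is then $3/4+1/4=1$, which proves (ii).

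Finally, the cubic part of $\HH$ is $\frac12\int h(|\nabla\phi|^2-(|\nabla|\phi)^2)$. It has no term with two factors $h$, and the mixed terms are covered by (ii). If $\xi+\xi'=-k$, then $2(\xi\cdot\xi'+|\xi||\xi'|)=|k|^2-(|\xi|-|\xi'|)^2\in[0,|k|^2]$. This bounds the term in which both large frequencies are carried by $\phi$, and proves (iii).
\end{proof}

In particular, for $\xi\in\Z^d_*$,
\begin{equation}\label{grad}
\wh{\nabla\HH}(\xi)=\Lambda(\xi)\wh z(\xi)+\sum_{j\ge2}(j+1)\sum_{\xi_1+\dots+\xi_j=\xi}m_{j+1}(\xi_1,\dots,\xi_j,-\xi)[\wh z(\xi_1),\dots,\wh z(\xi_j),\,\cdot\,].
\end{equation}
We call $\xi_1,\dots,\xi_j$ the \emph{inputs} of a term, and $\xi$ its \emph{output}.

\subsection{The main bootstrap proposition}
In the setting of Theorem \ref{main}, let
\[
s:=N_0+\tfrac12,\qquad L:=\min\{\e^{-M},\tfrac12\log(1/\tau)\}.
\]
Since $\tau\le\e^{MN_0}$, for small $\e$ we have
\begin{equation}\label{data}
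\|z(0)\|_{H^{s+1/4}}\lesssim\e,\qquad\|\Pi_{>\e^{-M}}z(0)\|_{H^{3/4}}\lesssim e^{-2L},\qquad L\ge\tfrac12MN_0\log(1/\e).
\end{equation}
We define the weight and the norm
\[
\omega(\mu):=\max\Big\{s\log(1+\mu),\ \min\{(\e^M\mu)^{1/200},L\}\Big\},\qquad\|z\|_\omega^2:=\sum_\xi e^{2\omega(|\xi|)}|\wh z(\xi)|^2 .
\]
Thus $\|z\|_{H^s}\le\|z\|_\omega\lesssim\|z\|_{H^s}+e^L\|\Pi_{>\e^{-M}}z\|$, and $\|z(0)\|_\omega\lesssim\e$.

\begin{proposition}\label{boot}
Let $g\notin\mathcal N$, and let $N_0$ be a multiple of $3$ that is large in terms of $M,d$. There are $\mathcal K\ge1$ and $c\in(0,1]$ such that the following holds for small $\e$. Let $T\le c\,\e^{-2}L$, and let $z\in C([0,T];H^{s+1/4})$ solve \eqref{eqz} and satisfy \eqref{data} and
\begin{equation}\label{BA}
\sup_{[0,T]}\|z(t)\|_\omega\le\be:=\mathcal K\e .
\end{equation}
Then $\|z(t)\|_\omega\le\be/2$ and $\|z(t)\|_{H^{s+1/4}}\lesssim\be^{1/2}e^{C\be^2t}$ on $[0,T]$.
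\end{proposition}

For fixed $\e$ the norm $\|\cdot\|_\omega$ is equivalent to that of $H^s$. So Theorem \ref{main} follows from Proposition \ref{boot}, the local theory and a continuity argument.

It remains to prove the proposition. Constants may depend on $g,\sigma,d,M,N_0$, but not on $\mathcal K$, $c$ or $\e$. We take $\e$ small in terms of everything else. Note that $T\le\e^{-M-2}$.

We record some properties of the weight. The function $\omega$ is nondecreasing and $\omega(\mu)/\mu$ is nonincreasing, so $\omega$ is subadditive. Since $300^{-1/200}>0.95$,
\begin{equation}\label{slow}
\omega(\lambda/150)\ge0.95\,\omega(2\lambda)\qquad\text{for large }\lambda .
\end{equation}
Next, if $\xi_1$ is the largest of $\xi_1,\dots,\xi_j$, then
\begin{equation}\label{split}
\sum_{i\ge2}|\xi_i|>X\quad\Longrightarrow\quad\sum_{i\geq 1}\omega(|\xi_i|)\ge2\omega(X/3).
\end{equation}
Indeed, the frequencies can be divided into two groups, each of total length at least $X/3$. If $|\xi_1|\ge X/3$, take $\{\xi_1\}$ as one group. Otherwise take the shortest initial segment of total length at least $X/3$.

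Finally, fix $J$ and let $s$ be large in terms of $J$ and $d$. Then \eqref{BA} implies
\begin{equation}\label{wiener}
\sum_\xi|\xi|^4e^{0.99\,\omega(|\xi|)}|\wh z(t,\xi)|\lesssim\be,\qquad\sum_{j\le J}\|\partial_t^jz(t)\|_{A^2}\lesssim\be .
\end{equation}
The first bound follows from the Cauchy--Schwarz inequality. For the second, note that by Lemma \ref{expansion}(i) the series \eqref{grad} converges from a small ball of $A^{m+3/2}$ to $A^m$, for each $m\geq 1$, and differentiate \eqref{eqz} repeatedly.

\section{Paralinearization}\label{S3}

For $\kk=(k_1,\dots,k_j)$ we define a $2\times2$ matrix $a_\kk(t,\xi)$ by
\[
a_\kk(t,\xi)u\cdot u':=(j+1)(j+2)\,m_{j+2}(k_1,\dots,k_j,\xi,-\xi-k)[\wh z(t,k_1),\dots,\wh z(t,k_j),u,u'] .
\]
The operator $e^{ik\cdot x}a_\kk(t,D)$, applied to $z$, collects the terms of \eqref{grad} in which one input is singled out and the others are $k_1,\dots,k_j$. The symmetries of $m_{j+2}$ give $a_{-\kk}(t,\xi+k)=a_\kk(t,\xi)^*$ on the lattice. The trace of $\E a_\kk$ involves only the two mixed entries of $a_\kk$. So by Lemma \ref{expansion}(ii), $a_\kk$ is holomorphic on $\Omega_\kk$ and
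\begin{equation}\label{abound}
|a_\kk(t,\xi)|+|\xi|^{1/2}|\tr(\E a_\kk(t,\xi))|\le C^j|\xi|^{3/2}\prod_i|k_i|^2|\wh z(t,k_i)| .
\end{equation}
Time derivatives obey the same bound, with the derivatives distributed over the factors $\wh z$.

Let $\Gamma_\kk=\{\xi\in\Z^d:\min(|\xi|,|\xi+k|)\ge10|\kk|\}$, and define
\[
S(t):=\Lambda+\sum_\kk e^{ik\cdot x}(\mathbf 1_{\Gamma_\kk}a_\kk)(t,D),\qquad R:=\nabla\HH(z)-Sz .
\]
Thus $i\partial_tz=\E(Sz+R)$.

\begin{lemma}\label{para}
The operator $S$ is symmetric, and $\partial_tS=S'+S''$, where for $|m|\le s+2$
\[
\|(S-\Lambda)f\|_{H^m}\lesssim\be\|f\|_{H^{m+3/2}},\quad\|S'f\|_{H^m}\lesssim\be\|f\|_{H^{m+1}},\quad\|S''f\|_{H^m}\lesssim\be^2\|f\|_{H^{m+3/2}}.
\]
Moreover, $\|R\|_{H^{s+1}}\lesssim\be^2$, and $\|\Pi_{>X}R\|_{H^{3/4}}\lesssim e^{-1.98\,\omega(X/33)}$ for all $X\ge1$.
\end{lemma}

\begin{proof}
On $\Gamma_\kk$ we have $|\xi+k|/|\xi|\in[0.9,1.1]$. Let $S'$ collect the terms with $j=1$ and $S''$ those with $j\ge2$. The operator bounds then follow from \eqref{abound}, \eqref{wiener} and Lemma \ref{expansion}(iii).

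Consider a nonlinear term of \eqref{grad}, with largest input $\xi_1$, and let $\Sigma=\sum_{i\ge2}|\xi_i|$. It belongs to $Sz$ exactly when $\min(|\xi_1|,|\xi|)\ge10\Sigma$. So $|\xi|,|\xi_1|<11\Sigma$ in every term of $R$. It follows that
\[
|\xi|^{s+1}\,|\xi|^{3/4}\prod_{i\geq1}|\xi_i|^{3/4}\lesssim j^{s+3}|\xi_1|^s\prod_{i\ge2}|\xi_i|^4 ,
\]
and Young's inequality gives the first bound on $R$. If $|\xi|>X$, then $\Sigma>X/11$. The second bound then follows from \eqref{split}, \eqref{wiener} and $|\xi|\le j\prod|\xi_i|$.
\end{proof}

\section{A linear estimate on a dyadic shell}\label{S4}

\subsection{Statement}
A \emph{symbol} is a finite family $a=(a_k)_{k\in\Z^d}$ of bounded smooth functions of $\xi\in\R^d$, with values in $2\times2$ matrices, which may also depend on $t$. It acts on $L^2(\T^d;\C^2)$ as $\sum_ke^{ik\cdot x}a_k(t,D)$. Composition corresponds to the product
\[
(aa')_m(\xi)=\sum_{k+k'=m}a_k(\xi+k')a'_{k'}(\xi).
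\]
The norm $\|a\|_*=\sum_k\sup_\xi|a_k(\xi)|$ is submultiplicative and dominates the operator norm. The \emph{width} $\wid(a)$ is the largest $|k|$ with $a_k\neq0$. We call $a$ \emph{scalar} if its values are multiples of the identity. If the values of $a$ commute with those of $a'$, then
\begin{equation}\label{comm}
[a,a']_m=\sum_{k+k'=m}\big(a_k(\xi+k')-a_k(\xi)\big)a'_{k'}(\xi)-\big(a'_{k'}(\xi+k)-a'_{k'}(\xi)\big)a_k(\xi).
\end{equation}
For general $a,a'$, the two sides of \eqref{comm} still have the same trace.

Let $N$ be a large parameter and $K$ a fixed positive integer. In this section we assume that
\begin{equation}\label{param}
b:=d(2d+3)+1,\quad Q:=N^{b+3},\qquad Q^8\le\lambda\le N^K,\quad T\le N^K,\quad1\le n\le\lambda^{1/20}.
\end{equation}
For a function $f(\xi)=\int\check f(y)e^{iy\cdot\xi}dy$ we set
\[
|f|_{\mathcal G}:=\int|\check f(y)|\,e^{(\lambda|y|)^{1/3}}dy .
\]
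Suppose that $f$ is supported in $|\xi|\le10\lambda$ and $|\partial^\alpha f|\le\mu C^{|\alpha|}(|\alpha|!)^2\lambda^{-|\alpha|}$ for all $\alpha$. Integration by parts gives $|\check f(y)|\lesssim\mu\lambda^d\exp(-c'(\lambda|y|)^{1/2})$ for some $c'>0$, and hence
\begin{equation}\label{gev}
|f|_{\mathcal G}\lesssim\mu .
\end{equation}
Fix a real cutoff $\wt\chi$ of Gevrey class $2$, equal to $1$ for $1/8\le|\xi|\le8$ and supported in $1/10\le|\xi|\le10$. Let $\Lambda_\lambda(\xi)=\wt\chi(\xi/\lambda)\Lambda(\xi)$. Let $\Pi_\lambda$ and $\wt\Pi_\lambda$ be the projections on $\{\lambda\le|\xi|\le2\lambda\}$ and on $\{\lambda/2\le|\xi|\le3\lambda\}$.

\begin{proposition}\label{linear}
There is $J=J(K,d)$ such that the following holds for large $N$. Let $P,P'$ be symbols on $[0,T]$, supported in $\lambda/5\le|\xi|\le5\lambda$. Assume that $P$ is self-adjoint on $L^2$, that $\wid(P)\le N$, and that
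\begin{gather}
\|\partial_t^j\partial_\xi^\alpha P\|_*+\lambda^{1/2}\|\partial_t^j\partial_\xi^\alpha\tr(\E P)\|_*\lesssim Q^{-3}\lambda^{3/2-|\alpha|}\qquad\text{for }j+|\alpha|\le J,\label{H1}\\
\sum_k|P_k|_{\mathcal G}\le\lambda^2,\qquad\sum_ke^{5n|k|/\lambda}|P'_k|_{\mathcal G}\le N^{-K-1}.\label{H2}
\end{gather}
If $v\in C^1([0,T];L^2)$ and $i\partial_tv=\E(\Lambda_\lambda+P+P')v+F$, then for $t\in[0,T]$
\begin{equation}\label{linest}
\|\Pi_\lambda v(t)\|\le Ce^{Cn/Q}\Big[\|\wt\Pi_\lambda v(0)\|+\int_0^T\|\wt\Pi_\lambda F\|\,dt'+e^{-n}\Big(\|v(0)\|+\int_0^T\|F\|\,dt'\Big)\Big].
\end{equation}
The constant $C$ and the threshold for $N$ depend only on $g,d,K$ and the constant in \eqref{H1}.
\end{proposition}

\subsection{A cutoff adapted to the resonances}
Let $\rho:=\lambda N^{-b}$, and note that $\rho\ge N^4$. We need a cutoff that is invariant under all resonant jumps $\xi\mapsto\xi+k$. The maximum in the proof below is a way of encoding Nekhoroshev's hierarchy of resonant zones.

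\begin{lemma}\label{cutoff}
There is a smooth $I_0:\R^d\to[0,1]$, equal to $1$ for $\lambda\le|\xi|\le2\lambda$ and supported in $\lambda/2\le|\xi|\le3\lambda$, such that $|\nabla I_0|\le4/\lambda$, $|\partial^\alpha I_0|\lesssim_\alpha(Q/(N\lambda))^{|\alpha|}$, and
\begin{equation}\label{invar}
I_0(\xi+k)=I_0(\xi)\qquad\text{if }k\in\Z^d,\ |k|\le N^2,\ |\xi\cdot k|\le2\rho .
\end{equation}
\end{lemma}

\begin{proof}
Let $\beta_0=0$ and $\beta_j=\rho N^{(2d+3)j}$ for $1\le j\le d$, so that $\beta_d=\lambda/N$. Let $\mathcal M$ range over the subspaces of $\R^d$ spanned by integer vectors of length at most $N^2$, including $\{0\}$. Define
\[
\Theta(\xi):=\max_{\mathcal M}\big(\beta_{\dim\mathcal M}^2+\dist(\xi,\mathcal M)^2\big)^{1/2}.
\]
This function is $1$-Lipschitz, and $|\xi|\le\Theta(\xi)\le|\xi|+\lambda/N$.

Let $k\in\Z^d$, $|k|\le N^2$ and $|\xi\cdot k|\le4\rho$. We claim that every maximizer $\mathcal M$ at $\xi$ contains $k$. Let $j=\dim\mathcal M$, and let $\pi$ be the orthogonal projection on $\mathcal M$. Comparison with $\{0\}$ gives $|\pi\xi|\le\beta_j$. Suppose that $k\notin\mathcal M$. The Gram determinant of independent integer vectors is at least $1$, so $|k-\pi k|\ge N^{-2d}$. With $\nu=(k-\pi k)/|k-\pi k|$ we get
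\[
|\xi\cdot\nu|\le N^{2d}(4\rho+N^2\beta_j)\le5\beta_{j+1}/N .
\]
Replacing $\mathcal M$ by $\mathcal M+\R k$ changes $\beta_{\dim\mathcal M}^2+\dist(\xi,\mathcal M)^2$ by $\beta_{j+1}^2-\beta_j^2-(\xi\cdot\nu)^2>0$. This contradiction proves the claim.

The claim gives $\Theta(\xi+k)\ge\Theta(\xi)$. If $|\xi\cdot k|\le3\rho$, it also applies to the pair $(\xi+k,-k)$, and so $\Theta(\xi+k)=\Theta(\xi)$.

Let $\psi:\R\to[0,1]$ be $4$-Lipschitz, equal to $1$ on $[0.9,2.1]$ and supported in $[0.6,2.4]$. Let $I_0$ be the convolution of $\psi(\Theta/\lambda)$ with a standard nonnegative mollifier supported in the ball of radius $\rho/N^2=N\lambda/Q$. Translations by vectors of this ball change $\xi\cdot k$ by at most $\rho$, which gives \eqref{invar}. The other properties are immediate.
\end{proof}

\subsection{Approximate invariants}
Let $\vartheta:=\lambda^{-1/4}$, so that $Q/\lambda\le\vartheta\le Q^{-2}$. We write $a\in\cS(\mu)$ if $\wid(a)=O(N)$, if $a$ is supported within distance $O(N)$ of $\{\lambda/5\le|\xi|\le5\lambda\}$, and if
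\[
\|\partial_t^j\partial_\xi^\alpha a\|_*\lesssim\mu\,(Q/(N\lambda))^{|\alpha|}.
\]
Implicit constants do not depend on $N,\lambda,n$. We shall perform a number of operations that depends only on $K$, and each uses at most one derivative. We take $J$ so large that $K+2$ derivatives remain at the end, and we do not count derivatives further. We need two subclasses of $\cS(\mu)$:
\begin{itemize}
\item $\cC(\mu)$ consists of the sums of a scalar symbol in $\cS(\mu)$ and a symbol in $\cS(\vartheta\mu)$;
\item $\cT(\mu)$ consists of the symbols $a\in\cS(\mu)$ with $\tr a\in\cS(\vartheta\mu)$.
\end{itemize}
A symbol is \emph{diagonal} if it commutes with $\E$, that is, if it equals $a_1+a_2\E$ with $a_1,a_2$ scalar. It is \emph{off-diagonal} if it anticommutes with $\E$, in which case it is traceless. Multiplication by $\E$ exchanges the diagonal elements of $\cC(\mu)$ and of $\cT(\mu)$. For $a\in\cS(\mu)$ and $a'\in\cS(\mu')$, formula \eqref{comm} gives the following rules.
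\begin{itemize}
\item[(R1)] $[a,a']\in\cT(\mu\mu')$.
\item[(R2)] $[a,a']\in\cS(\mu\mu'Q/\lambda)$ if one of the symbols is scalar, or if both are diagonal.
\item[(R3)] Let $a,a'$ be diagonal and $a\in\cC(\mu)$. If $a'\in\cC(\mu')$, then $[a,a']\in\cC(\mu\mu'Q/\lambda)$. If $a'\in\cT(\mu')$, then $[a,a']\in\cT(\mu\mu'Q/\lambda)$.
\end{itemize}

\begin{lemma}\label{invariants}
Let $\LL:=i\partial_t-\E(\Lambda_\lambda+P)$. There are symbols $\mathcal E\in\E+\cS(Q^{-3})$ and $I\in I_0+\cC(Q^{-1})$ such that $[\LL,\mathcal E]$ and $[\LL,I]$ belong to $\cS(\lambda^{3/2}Q^{-K})$.
\end{lemma}

\begin{proof}
We call the symbols in $\cS(\lambda^{3/2}Q^{-K})$ \emph{negligible}. Let $\mu_0=Q^{-3}\lambda^{3/2}$, so that $\E P\in\cT(\mu_0)$ by \eqref{H1}. For a symbol $G$ let $\ad_G=[G,\cdot\,]$ and $e_G=\sum_{p\le K}\ad_G^p/p!$. Note that $\Lambda_\lambda=\Lambda$ at all the points $\xi$ and $\xi+k$ that occur below.

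{\bf Step 1: removing the off-diagonal terms.} Suppose that
\begin{equation}\label{form}
\LL'=i\partial_t-\E\Lambda_\lambda-Z-Y,\qquad Z\in\cT(\mu_0),\quad Y\in\cT(\mu),\quad\mu\le\mu_0,
\end{equation}
with $Z$ diagonal. Split $Y=Y^{\rm d}+Y^{\rm o}$ into its diagonal and off-diagonal parts, and set
\[
G_k:=\frac{\E\,Y^{\rm o}_k}{\Lambda(\xi+k)+\Lambda(\xi)} .
\]
Then $G$ is off-diagonal, $G\in\cS(\mu\lambda^{-3/2})\subset\cS(Q^{-3})$, and $[G,\E\Lambda_\lambda]=-Y^{\rm o}$. Hence
\[
\ad_G\LL'=Y^{\rm o}-i\partial_tG-[G,Z+Y].
\]
By (R1), the last two terms lie in $\cT(\mu/Q)$, and $\ad_G^q\LL'\in\cT(\mu Q^{1-q})$ for $q\ge1$. So $e_G\LL'$ has the form \eqref{form}, with $Z+Y^{\rm d}$ in place of $Z$ and $\mu/Q$ in place of $\mu$.

We start from $\LL$, with $Z=0$ and $Y=\E P$, and repeat this $K$ times. We arrive at an operator which equals $\LL_1:=i\partial_t-\E\Lambda_\lambda-Z_1$ up to a negligible symbol, where $Z_1\in\cT(\mu_0)$ is diagonal.

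{\bf Step 2: removing the nonresonant terms.} Suppose now that \eqref{form} holds with $Z$ and $Y$ diagonal, and that each $Z_k$ is supported in $|\xi\cdot k|\le2\rho$. Let $\varphi$ be a smooth cutoff equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Set
\[
Y^{\rm r}_k:=\varphi(\xi\cdot k/\rho)Y_k,\qquad Y^{\rm n}:=Y-Y^{\rm r},\qquad G_k:=\frac{\E\,Y^{\rm n}_k}{\Lambda(\xi+k)-\Lambda(\xi)} .
\]
Since $\Lambda$ is a function of $|\xi|^2$, the denominator is $2\xi\cdot k+|k|^2$ times a function of size $\approx\lambda^{-1/2}$ with standard symbol bounds. On the support of $Y^{\rm n}_k$ it is therefore $\gtrsim\rho\lambda^{-1/2}\ge\lambda^{1/2}/Q$ in absolute value. Each $\xi$-derivative of the cutoff or of the inverse of the denominator costs $O(N/\rho)$, which is allowed in $\cS$. Thus $G$ is diagonal,
\[
G\in\cC(\mu\lambda^{-1/2}Q)\subset\cC(Q^{-2}\lambda),\qquad\ad_G\LL'=Y^{\rm n}-i\partial_tG-[G,Z+Y].
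\]
We have $\partial_tG\in\cS(\vartheta\mu/Q)\subset\cT(\mu/Q)$, because $\vartheta\le Q^{-2}$. By (R3), $[G,Z+Y]\in\cT(\mu/Q)$, and $\ad_G^q\LL'\in\cT(\mu Q^{1-q})$ for $q\ge1$. So $e_G\LL'$ has the same form, with $Z+Y^{\rm r}$ in place of $Z$ and $\mu/Q$ in place of $\mu$.

We start from $\LL_1$, with $Z=0$ and $Y=Z_1$. After $K$ repetitions $Y$ is negligible. Since $[Z,I_0]=0$ by \eqref{invar}, the commutator of the final operator with $I_0$ is negligible.

{\bf Step 3: going back.} Let $\LL'$ and $G$ be as in one of the repetitions above. Let $I'$ belong to $\cS(1)$ or $\E+\cS(1)$, and assume that it is diagonal if $G$ comes from Step 2. Since $\ad_G$ is a derivation,
\[
[\LL',e_{-G}I']=\sum_{p+q\le K}\frac{(-1)^p}{p!\,q!}\ad_G^p[\ad_G^q\LL',I'].
\]
This differs from $e_{-G}[e_G\LL',I']$ by terms of the same form with $p,q\le K$ and $p+q>K$. These terms are negligible. Indeed $q\ge1$, so $\ad_G^q\LL'\in\cS(\lambda^{3/2}Q^{-q})$, and each further $\ad_G$ gains a factor $Q^{-1}$, by (R1) in Step 1 and by (R2) in Step 2. So if $[e_G\LL',I']$ is negligible, then so is $[\LL',e_{-G}I']$.

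Start from $I_0$ and undo Step 2. By (R3) we obtain a diagonal element of $I_0+\cC(Q^{-1})$ whose commutator with $\LL_1$ is negligible. Then undo Step 1. By (R1) and (R2), the operators $\ad_G$ of that step map $\cC(1)$ into $\cS(\vartheta Q^{-3})$, so we stay in $I_0+\cC(Q^{-1})$. This gives $I$. To obtain $\mathcal E$, start from $\E$, which commutes with $\LL_1$, and undo Step 1.
\end{proof}

\subsection{Proof of Proposition \ref{linear}}
For large $N$, negligible symbols have norm at most $N^{-4K}$, and all the widths in Lemma \ref{invariants} are at most $N^2\le\lambda^{1/8}$.

{\bf Step 1: an $L^2$ bound.} Since $\Lambda_\lambda+P$ is self-adjoint,
\[
i\partial_t\langle\E V',V\rangle=\langle\E\LL V',V\rangle-\langle\E V',\LL V\rangle .
\]
Take $V'=\mathcal EV$. Then $\Re\langle\E\mathcal EV,V\rangle\approx\|V\|^2$, and the time derivative of this quantity is $O(\|\LL V\|\|V\|+N^{-4K}\|V\|^2)$. Since $T\le N^K$, Gronwall's inequality shows that
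\begin{equation}\label{L2}
\|\LL V\|\lesssim N^{-K-1}\|V\|+\|f\|\quad\Longrightarrow\quad\|V(t)\|\lesssim\|V(0)\|+\int_0^T\|f\|\,dt' .
\end{equation}

{\bf Step 2: smoothing in $\xi$.} We say that a symbol has \emph{range} at most $\ell'$ if the Fourier transforms of its components are supported in $|y|\le\ell'$. Ranges and widths add under products. Bernstein's inequality gives $\|\nabla_\xi a\|_*\lesssim\ell'\|a\|_*$ for such a symbol.

Let $\ell=\lambda^{-1/2}$. Define $a^\flat$ by multiplying the Fourier transform of each $a_k$ by $\varphi(2|y|/\ell)$. Then $a^\flat$ has range at most $\ell$, and
\begin{equation}\label{flat}
\|a^\flat\|_*\lesssim\|a\|_*,\qquad\|a-a^\flat\|_*\lesssim e^{-\lambda^{1/6}/2}\sum_k|a_k|_{\mathcal G}.
\end{equation}
The corresponding convolution kernel has integral one, and all its other moments vanish. By Taylor's formula, if $a\in\cS(1)$, then $a-a^\flat$ and its first derivatives in $t$ and $\xi$ have norm $\lesssim(Q/(\lambda\ell))^K\le Q^{-3K}$. Therefore $I^\flat=I_1+I_2$, where $I_1$ is scalar and
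\begin{equation}\label{Iflat}
\|I^\flat-I_0\|_*\lesssim Q^{-1},\qquad\|I_1\|_*,\|I^\flat\|_*\le2,\qquad\|\nabla_\xi I_1\|_*\le5/\lambda,\qquad\|I_2\|_*\le\vartheta .
\end{equation}
Let $\LL^\flat=i\partial_t-\E(\Lambda_\lambda+P)^\flat$. By \eqref{gev}, \eqref{H2} and \eqref{flat} we have $\|\LL-\LL^\flat\|_*\lesssim\lambda^2e^{-\lambda^{1/6}/2}$. Hence $[\LL^\flat,I^\flat]$ has norm at most $N^{-3K}$. It has range at most $2\ell$ and width at most $2N^2$.

{\bf Step 3: conjugation.} Let $A=e^{ik\cdot x}a(D)$ have range at most $2\ell$. We claim that
\begin{equation}\label{conj}
\|e^{\theta I^\flat}Ae^{-\theta I^\flat}\|_{L^2\to L^2}\lesssim e^{5n|k|/\lambda}\|A\|_*\qquad\text{for }|\theta|\le n .
\end{equation}
The left-hand side is at most $\sum_jn^j\|A_j\|_*/j!$, where $A_j=\ad_{I^\flat}^jA$. The symbol $A_j$ has width at most $|k|+jN^2$ and range at most $(j+2)\ell$. We estimate $[I_1,A_j]$ by \eqref{comm} and Bernstein's inequality, and $[I_2,A_j]$ trivially. For $j\le22n$ this gives
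\[
\|A_{j+1}\|_*\le\Big(\frac{5(|k|+jN^2)}\lambda+CN^2(j+2)\ell+2\vartheta\Big)\|A_j\|_*\le\Big(\frac{5|k|}\lambda+\frac1n\Big)\|A_j\|_*,
\]
because $n\le\lambda^{1/20}$ and $N^2\le\lambda^{1/8}$. So the terms with $j\le22n$ contribute at most $e^{1+5n|k|/\lambda}\|A\|_*$. For $j>22n$ we use $\|A_j\|_*\le4^j\|A\|_*$ and $(4n)^j/j!\le2^{-j}$. This proves \eqref{conj}.

We apply \eqref{conj} to the components of $[\LL^\flat,I^\flat]$ and of $(\E P')^\flat$. For the errors $[\LL-\LL^\flat,I^\flat]$ and $\E P'-(\E P')^\flat$, conjugation costs at most $e^{4n}$, and this is absorbed by the factor $e^{-\lambda^{1/6}/2}$. Using \eqref{H2}, we obtain, for $|\theta|\le n$,
\begin{equation}\label{conj2}
\|e^{\theta I^\flat}[\LL,I^\flat]e^{-\theta I^\flat}\|_{L^2\to L^2}\lesssim N^{-3K},\qquad\|e^{nI^\flat}\E P'e^{-nI^\flat}\|_{L^2\to L^2}\lesssim N^{-K-1}.
\end{equation}

{\bf Step 4: conclusion.} The function $V=e^{nI^\flat}v$ satisfies
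\[
\LL V=\Big(\int_0^ne^{\theta I^\flat}[\LL,I^\flat]e^{-\theta I^\flat}d\theta+e^{nI^\flat}\E P'e^{-nI^\flat}\Big)V+e^{nI^\flat}F .
\]
By \eqref{conj2}, the bound \eqref{L2} applies with $f=e^{nI^\flat}F$.

It remains to replace $I^\flat$ by $I_0$. For $|\theta|\le n$, conjugation by $e^{\theta I_0}$ multiplies the components of $I^\flat-I_0$ by factors of size at most $e^{4nN^2/\lambda}\le2$. We differentiate $e^{\theta I_0}e^{-\theta I^\flat}$ and $e^{\theta I^\flat}e^{-\theta I_0}$ in $\theta$, and use \eqref{Iflat} and Gronwall's inequality. Both operators have norm at most $e^{Cn/Q}$. Hence
\[
\|e^{nI_0}v(t)\|\lesssim e^{Cn/Q}\Big(\|e^{nI_0}v(0)\|+\int_0^T\|e^{nI_0}F\|\,dt'\Big).
\]
By Lemma \ref{cutoff}, $e^n\|\Pi_\lambda f\|\le\|e^{nI_0}f\|\le e^n\|\wt\Pi_\lambda f\|+\|f\|$ for any $f$. This proves \eqref{linest}.\qed

\section{Energy estimates I: low and intermediate frequencies}\label{S5}

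We return to the solution $z$ of Proposition \ref{boot}.

\subsection{Low frequencies}

\begin{lemma}\label{low}
There is $\delta=\delta(M,d)\in(0,1)$ such that, if $s$ is large in terms of $M$ and $d$, then
\[
\sup_{[0,T]}\|\Pi_{\le\lambda_-}z(t)\|_\omega\lesssim\e,\qquad\lambda_-:=\e^{-\delta}.
\]
\end{lemma}

\begin{proof}
Let $r=M+6$ and $X=\lambda_-^3$. In this proof $p$ denotes exponents that may change from line to line but depend only on $r$ and $d$. In particular they do not depend on $s$.

{\bf Step 1.} Let $u_\xi$ be the Fourier coefficients of $(z^1+iz^2)/\sqrt2$. We work with polynomials in $(u_\xi,\overline{u_\xi})_{|\xi|\le X}$ whose monomials have zero total momentum. Let $\HH'$ be the Taylor polynomial of degree $r$ of $\HH(\Pi_{\le X}z)$. Its quadratic part is $\sum\Lambda(\xi)|u_\xi|^2$, and its coefficients are $O(X^p)$. Let
\[
\mathcal J:=\sum_{|\xi|\le\lambda_-}|\xi|^{2s}|u_\xi|^2\approx\|\Pi_{\le\lambda_-}z\|_\omega^2 .
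\]
Call a monomial \emph{resonant} if, on each sphere $|\xi|=\text{const}$, it has as many factors $u$ as factors $\overline u$. Resonant monomials Poisson-commute with $\mathcal J$. On any other monomial of degree at most $r$, the bracket with the quadratic part of $\HH'$ acts as multiplication by a number of modulus $\gtrsim X^{-p}$, by Lemma \ref{divisors}.

The Birkhoff algorithm therefore yields homogeneous polynomials $\chi_3,\dots,\chi_r$, with coefficients $O(X^p)$, such that $e^{\ad\chi_r}\cdots e^{\ad\chi_3}\HH'$ is resonant modulo terms of degree greater than $r$. Here $\ad\chi=\{\chi,\cdot\,\}$, and the exponentials act on formal power series. Let $\mathcal F$ be the truncation at degree $r$ of $e^{-\ad\chi_3}\cdots e^{-\ad\chi_r}\mathcal J$. Then $\mathcal F-\mathcal J$ has degree at least $3$, and $\{\HH',\mathcal F\}$ contains only terms of degree between $r+1$ and $2r$.

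{\bf Step 2.} Each monomial of $\mathcal F$ or $\{\HH',\mathcal F\}$ has a coefficient $\lesssim X^p\min(\lambda_-,\xi^*)^{2s}$, where $\xi^*$ is its largest frequency. Indeed, this holds for $\mathcal J$. It is preserved by brackets with the $\chi_j$ and $\HH'$, since by conservation of momentum the contracted frequency is at most $r$ times the largest remaining one.

The two largest frequencies of a monomial are comparable, and there are $O(X^p)$ monomials. Therefore
\[
|\mathcal F-\mathcal J|\lesssim X^p\be^3,\quad|\{\HH',\mathcal F\}|\lesssim X^p\be^{r+1},\quad|d\mathcal F(z)f|\lesssim X^p\be\min\big(\|f\|_{H^s},\lambda_-^{2s}\|f\|\big).
\]
The function $z'=\Pi_{\le X}z$ solves $i\partial_tz'=\E\nabla\HH'(z')+f_1+f_2$. Here $f_1$ collects the terms of degree at least $r$ in $z'$, and $f_2$ the terms with an input larger than $X$. By Lemma \ref{expansion}(i),
\[
\|f_1\|_{H^s}\lesssim X^{3/2}\be^r,\qquad\|f_2\|\lesssim X^{3/2-s}\be^2 .
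\]
Hence $|\partial_t\mathcal F(z')|\lesssim X^p(\be^{r+1}+\lambda_-^{-s})$. Choose $\delta$ so that $X^p\le\e^{-1/2}$, and then take $s\ge(r+1)/\delta$. Since $T\le\e^{-M-2}$, we obtain $\mathcal J(t)\le\mathcal J(0)+\e^2$.
\end{proof}

\subsection{Intermediate frequencies}
Let $\lambda_+:=33\,\e^{-M}L^{200}$, so that $\lambda_+\le33\,\e^{-201M}$.

\begin{lemma}\label{mid}
If $s$ is large in terms of $M$ and $d$, then on $[0,T]$
\[
\|\Pi_{\le2\lambda_+}z(t)\|_\omega\lesssim\e,\qquad\|\Pi_{\lambda_+}z(t)\|\lesssim e^{-1.6L}.
\]
\end{lemma}

\begin{proof}
Define $N$ by $Q=N^{b+3}=\e^{-\delta/9}$. Choose $K=K(M,d)$ so that $N^K\ge\e^{-202M}$, and let $J$ be given by Proposition \ref{linear}. These choices are independent of $s$. Fix $\lambda\in[\lambda_-/2,\lambda_+]$ and let
\[
n:=2\omega(2\lambda).
\]
For small $\e$, the conditions \eqref{param} hold and $\be\le Q^{-3}$.

{\bf Step 1: the linear part.} Let $\chi$ be a real cutoff of Gevrey class $2$, equal to $1$ for $1/4\le|\xi|\le4$ and supported in $1/5\le|\xi|\le5$. For $|\kk|\le\lambda/50$ let
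\[
a^\lambda_\kk(t,\xi):=\chi((\xi+k)/\lambda)\,a_\kk(t,\xi)\,\chi(\xi/\lambda),
\]
and define
\[
P:=\sum_{|\kk|\le N}e^{ik\cdot x}a_\kk^\lambda(t,D),\qquad P':=\sum_{N<|\kk|\le\lambda/50}e^{ik\cdot x}a^\lambda_\kk(t,D).
\]
The operator $P$ is self-adjoint. The set $\Omega_\kk$ contains a complex neighborhood, of radius comparable to $\lambda$, of the support of $a^\lambda_\kk$. So \eqref{abound}, Cauchy's estimates and \eqref{wiener} give \eqref{H1}. By \eqref{gev} they also give
\[
|a^\lambda_\kk|_{\mathcal G}\le C^j\lambda^{3/2}\prod_i|k_i|^2|\wh z(k_i)|,
\]
and hence the first bound in \eqref{H2}.

For $\mu\le\lambda/50$ we have $\omega(\mu)/\mu\ge50\,\omega(\lambda/50)/\lambda\ge47\,\omega(2\lambda)/\lambda$, by \eqref{slow}. So $5n\mu/\lambda\le\omega(\mu)/4$. Using the subadditivity of $\omega$ and \eqref{wiener}, we find
\[
\sum_{N<|\kk|\le\lambda/50}e^{5n|\kk|/\lambda}|a_\kk^\lambda|_{\mathcal G}\lesssim\lambda^{3/2}e^{-0.7\,\omega(N)}\le N^{3K/2-0.7s}.
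\]
For $s$ large, this gives the second bound in \eqref{H2}.

{\bf Step 2: the source.} Let $F:=\E\nabla\HH(z)-\E(\Lambda_\lambda+P+P')z$. Then $\|F\|\lesssim\be$. Consider a nonlinear term of \eqref{grad} with output $\lambda/2\le|\xi|\le3\lambda$. If the inputs other than the largest one have total length at most $\lambda/50$, then both cutoffs $\chi$ are equal to $1$, and the term cancels in $F$. For all the other terms, \eqref{split} applies with $X=\lambda/50$. By \eqref{wiener} and \eqref{slow},
\[
\|\wt\Pi_\lambda F\|\lesssim\lambda^{3/4}e^{-1.98\,\omega(\lambda/150)}\le\lambda^{3/4}e^{-1.88\,\omega(2\lambda)}.
\]

{\bf Step 3: conclusion.} We have $e^{\omega(2\lambda)}\ge(2\lambda)^s\ge\e^{-\delta s}$. So for $s$ large and $\e$ small, both $T\lambda$ and $e^{Cn/Q}$ are at most $e^{0.1\,\omega(2\lambda)}$. Proposition \ref{linear} gives
\begin{equation}\label{band}
\|\Pi_\lambda z(t)\|\lesssim e^{Cn/Q}\|\wt\Pi_\lambda z(0)\|+e^{-1.6\,\omega(2\lambda)}.
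\end{equation}
There are two cases. If $\omega(2\lambda)=s\log(1+2\lambda)$, then $n\le Q$ and $e^{\omega(2\lambda)}\lesssim\lambda^s$. Otherwise $\lambda/2>\e^{-M}$ and $\omega(2\lambda)\le L$, so that $\|\wt\Pi_\lambda z(0)\|\lesssim e^{-2\omega(2\lambda)}$ by \eqref{data}. In both cases
\[
e^{\omega(2\lambda)}\|\Pi_\lambda z(t)\|\lesssim\|\wt\Pi_\lambda z(0)\|_{H^s}+\e^2 .
\]
We sum the squares over the $O(\log(1/\e))$ values $\lambda=2^{-j}\lambda_+\ge\lambda_-/2$, $j\geq 0$. Together with Lemma \ref{low}, this proves the first bound.

For $\lambda=\lambda_+$ we have $L\le\omega(2\lambda)\lesssim L$ and $\|\wt\Pi_\lambda z(0)\|\lesssim e^{-2L}$, by \eqref{data}. The second bound then follows from \eqref{band}.
\end{proof}

\section{Energy estimates II: very high frequencies}\label{S6}

By Lemma \ref{para}, $\langle Sw,w\rangle\approx\|w\|^2_{H^{3/4}}$. Let $\Pi$ be the identity or one of the projections $\Pi_{>X}$. If $w=\Pi w$ and $i\partial_tw=\E\Pi Sw+f$, then
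\begin{equation}\label{energy}
\partial_t\langle Sw,w\rangle=\langle(S'+S'')w,w\rangle+2\Re\langle Sw,-if\rangle ,
\end{equation}
because $\E\Pi$ is self-adjoint. When $w$ and $f$ are only continuous with values in $H^{3/4}$, this identity is justified by mollifying in time and using Friedrichs' lemma, since $S$ is $C^1$ in time as a map from $H^{3/4}$ to $H^{-3/4}$.

\subsection{The top norm}
As in \cite{ABZ,IP}, we differentiate the equation with powers of the quasilinear operator itself.

\begin{lemma}\label{top}
On $[0,T]$ we have $\|z(t)\|_{H^{s+1/4}}\lesssim\be^{1/2}e^{C\be^2t}$.
\end{lemma}

\begin{proof}
Let $\mathcal A=\E S$, $l=2N_0/3$ and $W=\mathcal A^lz$. By Lemma \ref{para}, $\mathfrak e:=\langle SW,W\rangle\approx\|z\|^2_{H^{s+1/4}}$. Moreover,
\[
i\partial_tW=\mathcal AW+i\sum_{j<l}\mathcal A^j\E(S'+S'')\mathcal A^{l-1-j}z+\mathcal A^l\E R .
\]
We apply \eqref{energy}. The terms that contain $S''$ are $O(\be^2\mathfrak e)$. For the other terms we use only $\|z\|_{H^s}\le\be$. Since $s-3l/2=1/2$, Lemma \ref{para} gives
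\[
\|W\|_{H^{1/2}}+\|SW\|_{H^{-1}}\lesssim\be,\qquad\|\mathcal A^j\E S'\mathcal A^{l-1-j}z\|_{H^1}+\|\mathcal A^l\E R\|_{H^1}\lesssim\be^2 .
\]
So these terms are $O(\be^3)$, and $\partial_t\mathfrak e\lesssim\be^2(\mathfrak e+\be)$. The lemma follows from Gronwall's inequality.
\end{proof}

\subsection{The tail}

\begin{lemma}\label{tail}
Let $w=\Pi_{>2\lambda_+}z$. On $[0,T]$ we have $\|w(t)\|_{H^{3/4}}\lesssim e^{C\be^2t}e^{-1.5L}$.
\end{lemma}

\begin{proof}
We apply \eqref{energy} with $\Pi=\Pi_{>2\lambda_+}$ and $f=\E\Pi\big(S(z-w)+R\big)$. The operator $S$ changes the size of a frequency by a factor of at most $1.1$. So $\Pi S(z-w)$ depends only on $\Pi_{\lambda_+}z$. Also $\omega(2\lambda_+/33)\ge L$. By Lemmas \ref{para} and \ref{mid},
\[
\|f\|_{H^{3/4}}\lesssim\lambda_+^{9/4}e^{-1.6L}+e^{-1.98L}.
\]
If $N_0$ is large, then $T\lambda_+^{9/4}\le e^{0.1L}$ by \eqref{data}. Thus $\int_0^T\|f\|_{H^{3/4}}\,dt\lesssim e^{-1.5L}$. Since $w$ has only frequencies above $\lambda_+\ge\e^{-2}$,
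\[
|\langle(S'+S'')w,w\rangle|\lesssim(\be\lambda_+^{-1/2}+\be^2)\|w\|^2_{H^{3/4}}\lesssim\be^2\|w\|^2_{H^{3/4}} .
\]
We conclude by Gronwall's inequality and \eqref{data}.
\end{proof}

\subsection{Proof of Proposition \ref{boot}}
Given $\mathcal K$, choose $c$ so small that $C\be^2T\le L/(10N_0)$, with $C$ as in Lemmas \ref{top} and \ref{tail}. We interpolate between these two lemmas. The weight of $H^{3/4}$ in the interpolation is $1/(4N_0)$, so
\[
\|w(t)\|_{H^s}\lesssim\exp\Big(\frac L{10N_0}-\frac{1.5L}{4N_0}\Big)\le e^{-L/(4N_0)}\le\e .
\]
In the last step we used \eqref{data} and $M\ge10$. Lemma \ref{tail} also gives $e^L\|w(t)\|\lesssim e^{-0.4L}\le\e$. Hence $\|w(t)\|_\omega\lesssim\e$.

Together with Lemma \ref{mid}, this shows that $\|z(t)\|_\omega\le C_0\e$ on $[0,T]$, where $C_0$ does not depend on $\mathcal K$. We take $\mathcal K\geq2C_0$. The bound on the top norm is Lemma \ref{top}. This completes the proof of Proposition \ref{boot}, and therefore of Theorem \ref{main}.\qed

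\end{document}
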